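\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newtheorem{mainconjecture}[mainresult]{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Random height functions are localised on transitive graphs of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random integer-valued height function on an infinite graph is localised if the height at a fixed vertex stays tight while the boundary recedes to infinity. This is expected to happen on every transient transitive graph. For models with hard constraints, such as uniform homomorphisms to $\Z$ and uniform Lipschitz functions, earlier proofs need the graph to be a tree, a high-dimensional lattice, or a sufficiently good expander.

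We prove localisation on every transitive graph of exponential growth, for every even convex potential and hence at every temperature. For homomorphisms and $1$-Lipschitz functions we obtain exponential tail bounds that hold in every domain and depend only on the growth rate. The results cover all non-amenable transitive graphs, and all Cayley graphs of solvable or linear groups that are not virtually nilpotent.
\end{abstract}

\section{Introduction}

A basic question about a random surface is whether it is flat or rough. For the Gaussian free field on a graph the answer is classical: its variance is an effective resistance, so it stays bounded exactly when the graph is transient. Integer-valued surfaces admit no such formula. Two much studied examples are the uniformly random Lipschitz function and the uniformly random homomorphism to $\Z$ of Benjamini, H\"aggstr\"om, and Mossel~\cite{BHM}.

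Let $G=(V,E)$ be an infinite, connected, locally finite graph. For $\Lambda\subseteq V$, let $N(\Lambda)$ be the set of vertices outside $\Lambda$ that have a neighbour in $\Lambda$. A \emph{potential} is a non-constant, even, convex function $U:\Z\to[0,\infty]$ with $U(0)=0$ and $U(1)<\infty$. For finite $\Lambda$, let $\mu_\Lambda$ be the probability measure on functions $\varphi:V\to\Z$ vanishing outside $\Lambda$ with
\[
\mu_\Lambda(\varphi)\ \propto\ \exp\Big(-\sum_{xy\in E}U(\varphi_x-\varphi_y)\Big).
\]
If $U$ is $0$ on $[-M,M]$ and infinite elsewhere, this is the \emph{uniform $M$-Lipschitz function}. If $G$ is bipartite, we call its classes \emph{even} and \emph{odd}. For finite $\Lambda$ such that all vertices of $N(\Lambda)$ are even, the \emph{uniform homomorphism} on $\Lambda$ is a uniformly random $h:\Lambda\cup N(\Lambda)\to\Z$ that vanishes on $N(\Lambda)$ and changes by exactly $1$ along every edge.

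We call such a model \emph{localised} if the height at a fixed vertex is tight along some sequence of sets $\Lambda$ exhausting $V$. The analogy with the free field leads to the following prediction (for $\Z^d$, see the discussion in~\cite{Peled}).

\begin{mainconjecture}\label{conj}
On a transient transitive graph, the height function with any potential is localised, and so is the uniform homomorphism if the graph is bipartite.
\end{mainconjecture}

Transience cannot be dropped: homomorphisms on $\Z^2$~\cite{CPST,DHLRR} and $1$-Lipschitz functions on the triangular lattice~\cite{GM} are not localised. The conjecture holds for potentials that can be compared with the free field, such as quadratic ones~\cite{FP} and, more generally, those for which $e^{-U}$ has positive Fourier transform~\cite{vEL}. The uniform models are not of this kind.

For the uniform models, Peled~\cite{Peled} proved that homomorphisms and $1$-Lipschitz functions on $\Z^d$ are localised when $d$ is large, following work of Kahn~\cite{Kahn} and Galvin~\cite{Galvin} on the hypercube. Peled, Samotij, and Yehudayoff~\cite{PSYexp} proved flatness on finite expanders with sufficiently strong expansion, and Krueger, Li, and Park~\cite{KLP} relaxed this requirement. Trees can be treated recursively~\cite{BHM,PSYtree}; in particular, Lammers and Toninelli~\cite{LT} proved localisation on trees of minimum degree at least~$3$.

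In this paper we prove Conjecture~\ref{conj} for all transitive graphs of exponential growth. Let $B(o,r)$ be the ball of radius $r$ around a vertex $o$. The \emph{growth rate} of $G$ is $\gr:=\limsup_{r\to\infty}|B(o,r)|^{1/r}$, and $G$ has \emph{exponential growth} if $\gr>1$. For a potential $U$, set $\zeta_U:=\sum_{j\geq0}e^{-U(j)}$, which is finite by convexity.

\begin{mainresult}\label{main:potential}
Let $G$ be a transitive graph with $\gr>1$, let $o\in V$, and let $U$ be a potential. Set $p:=(1-\gr^{-1})/(7\zeta_U)$. There are finite sets $\Lambda_1\subseteq\Lambda_2\subseteq\cdots$ exhausting $V$ such that
\[
\mu_{\Lambda_n}(\varphi_o=0)\geq p\qquad\text{and}\qquad \mu_{\Lambda_n}(|\varphi_o|\geq t)\leq 2e^{-2pt}
\]
for all $n$ and all $t\geq 0$, and such that $\mu_{\Lambda_n}$ converges to a Gibbs measure on $\Z^V$.
\end{mainresult}

Since $\beta U$ is a potential for every $\beta>0$, these models have no roughening transition. For homomorphisms there is no need to choose the sets $\Lambda_n$.

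\begin{mainresult}\label{main:hom}
Let $G$ be a bipartite transitive graph with $\gr>1$, and set $p:=(1-\gr^{-2})/7$. For every finite $\Lambda$ such that all vertices of $N(\Lambda)$ are even, and every even $o\in\Lambda$, the uniform homomorphism $h$ on $\Lambda$ satisfies
\[
\mathbb P(h_o=0)\geq p\qquad\text{and}\qquad \mathbb P(|h_o|\geq t)\leq 2e^{-pt}\quad\text{for all }t\geq0 .
\]
As $\Lambda$ increases to $V$, the law of $h$ converges to a measure on homomorphisms $G\to\Z$ that is invariant under all automorphisms of $G$ preserving the two classes.
\end{mainresult}

The same tail bound, shifted by one, holds for $1$-Lipschitz functions on graphs that need not be bipartite.

\begin{maincorollary}\label{cor:Lip}
Let $G$ be a transitive graph with $\gr>1$, and set $p:=(1-\gr^{-2})/7$. For every finite $\Lambda$, every $o\in\Lambda$ and every $t\geq 0$, the uniform $1$-Lipschitz function satisfies $\mu_\Lambda(|\varphi_o|\geq t)\leq 2e^{-p(t-1)}$.
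\end{maincorollary}

\begin{proof}
We use a version of Yadin's bijection (see~\cite{Peled}). Let $G'$ be the graph on $V\times\{0,1\}$ in which $(v,0)$ and $(w,1)$ are adjacent if $d_G(v,w)\leq1$. It is connected, bipartite and transitive, and has the same growth rate as $G$. We take $V\times\{0\}$ as its even class. Given an integer-valued $\varphi$, let $h(v,0)$ be the even and $h(v,1)$ the odd element of $\{\varphi_v,\varphi_v+1\}$. Then $|\varphi_v-\varphi_w|\leq1$ if and only if $|h(v,0)-h(w,1)|=|h(v,1)-h(w,0)|=1$.

Hence the uniform homomorphism on $(\Lambda\times\{0\})\cup((\Lambda\cup N(\Lambda))\times\{1\})$ corresponds to a uniform $1$-Lipschitz function $\varphi'$ on $\Lambda\cup N(\Lambda)$ with values in $\{-1,0\}$ on $N(\Lambda)$. By monotonicity in the boundary values (Section~\ref{sec:lattice}), $\varphi'+1$ stochastically dominates $\mu_\Lambda$. As $h(o,0)\geq\varphi'_o$, we get $\mu_\Lambda(\varphi_o\geq t)\leq\mathbb P(h(o,0)\geq t-1)$. For $t>1$ the claim now follows from Theorem~\ref{main:hom} and symmetry, and for $t\leq1$ it is trivial.
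\end{proof}

These results need no unimodularity, and they apply to amenable graphs such as the Cayley graphs of lamplighter groups.

\begin{maincorollary}
Conjecture~\ref{conj} holds for all non-amenable transitive graphs, and for all locally finite Cayley graphs of solvable or linear groups that are not virtually nilpotent.
\end{maincorollary}

\begin{proof}
Non-amenable graphs have exponential growth. So do the groups in question, by the theorems of Milnor~\cite{Milnor}, Wolf~\cite{Wolf}, and Tits~\cite{Tits}.
\end{proof}

We remark that the idea of playing a supermultiplicative lower bound on correlations against exponential growth is due to Hutchcroft~\cite{Hutchcroft}, who used it to show that critical percolation on such graphs has no infinite clusters. There, the opposing upper bound comes from the sharpness of the phase transition. Here it comes from raising the boundary heights one vertex at a time.

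Section~\ref{sec:prelim} fixes notation and collects the known correlation inequalities that we need. Section~\ref{sec:sketch} outlines the argument, and Section~\ref{sec:proof} carries it out. Section~\ref{sec:remarks} discusses what the method leaves open.

\section{Preliminaries}\label{sec:prelim}

From now on, $G$ is infinite and connected, and has maximum degree $\Delta<\infty$.

\subsection{Models and boundary conditions}

To treat both theorems together, we halve the heights of homomorphisms. A \emph{model} is one of the following, and comes with a set $V_0\subseteq V$ and two numbers $\ell$ and $\zeta\geq1$.
\begin{itemize}
\item[(P)] $U$ is a potential, $V_0:=V$, $\ell:=1$ and $\zeta:=\zeta_U$.
\item[(H)] $G$ is bipartite, $V_0$ is its even class, $\ell:=2$ and $\zeta:=1$. We set $U(\pm\frac12):=0$, and $U:=\infty$ on the rest of $\Z+\frac12$.
\end{itemize}
A \emph{domain} is a finite set $\Lambda\subseteq V$ with $N(\Lambda)\subseteq V_0$. A \emph{configuration} is a function $\varphi$ on $\Lambda\cup N(\Lambda)$ with values in $\Z$ on $V_0$ and in $\Z+\frac12$ elsewhere. Its \emph{weight} is
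\[
W(\varphi):=\prod_{xy}e^{-U(\varphi_x-\varphi_y)},
\]
where the product is over the edges with an end in $\Lambda$. For a set $A$ of configurations, let $W(A):=\sum_{\varphi\in A}W(\varphi)$.

If $\tau:N(\Lambda)\to\Z$ takes its values in a set of two consecutive integers, then the configurations extending $\tau$ have positive and finite total weight. We write $\mu^\tau_\Lambda$ for the probability measure on them that is proportional to $W$, and $\mu_\Lambda$ if $\tau\equiv0$. In case (H), $\mu_\Lambda$ is the law of $h/2$. Finally, for $x\in V_0$ we set
\[
s_x:=\mathbf 1\{\varphi_x\geq1\}.
\]

\subsection{Lattice inequalities}\label{sec:lattice}

Let $\vee$ and $\wedge$ denote the pointwise maximum and minimum. As $U$ is convex, $W$ satisfies the \emph{lattice condition} $W(\varphi)W(\psi)\leq W(\varphi\vee\psi)W(\varphi\wedge\psi)$.

\begin{theorem}[\cite{AD,FKG}]\label{thm:AD}
Let $W$ be a non-negative function on configurations that satisfies the lattice condition.
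\begin{enumerate}[label={\normalfont(\roman*)}]
\item For all sets $A,B$ of configurations, $W(A)W(B)\leq W(A\vee B)W(A\wedge B)$, where $A\vee B:=\{\varphi\vee\psi:\varphi\in A,\psi\in B\}$ and $A\wedge B$ is defined likewise.
\item If $W$ is a probability measure, then any two bounded increasing functions have non-negative covariance.
\end{enumerate}
\end{theorem}

These inequalities are usually stated for finite lattices. Our version follows by restricting the heights to $[-n,n]$ and letting $n\to\infty$. By (i), $\mu_\Lambda^\tau$ is stochastically increasing in $\tau$. In particular, if $\tau$ takes values in $\{0,1\}$, then for every $x\in\Lambda$ and every $k$,
\begin{equation}\label{eq:sandwich}
\mu_\Lambda(\varphi_x\geq k)\ \leq\ \mu^\tau_\Lambda(\varphi_x\geq k)\ \leq\ \mu_\Lambda(\varphi_x\geq k-1).
\end{equation}

\subsection{Log-concavity and monotonicity in the domain}

The next two lemmas are known, and we include their short proofs. The first rests on the log-concavity of the height at a vertex (see~\cite{Kahn,Sheffield}).

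\begin{lemma}\label{lem:logconcave}
Let $\Lambda$ be a domain, let $x\in\Lambda\cap V_0$, and set $q:=\mu_\Lambda(\varphi_x=0)$. Then $\mu_\Lambda(\varphi_x=k)\leq q$ for all $k\in\Z$, and $\mu_\Lambda(|\varphi_x|\geq t)\leq2e^{-2qt}$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Let $A_{i,k}$ be the set of configurations that equal $i$ on $N(\Lambda)$ and $k$ at $x$. Set $w_k:=W(A_{0,k})$, so that $W(A_{i,k})=w_{k-i}$ and $w_{-k}=w_k$. For $a>b$, Theorem~\ref{thm:AD}(i) applied to $A_{0,a}$ and $A_{1,b+1}$ gives $w_aw_b\leq w_{a-1}w_{b+1}$. Thus $(w_k)$ is symmetric and log-concave without internal zeros, and so $w_k\leq w_0$.

Log-concavity also gives $w_{k+j}w_0\leq w_kw_j$ for $j,k\geq0$. Summing over $j$, the tails $T_k:=\sum_{j\geq k}w_j$ satisfy $w_k\geq T_kw_0/T_0=\frac{2q}{1+q}T_k$. Hence $T_{k+1}\leq\frac{1-q}{1+q}T_k\leq e^{-2q}T_k$, which proves the tail bound.
\end{proof}

The second lemma goes back to~\cite{BHM} (see also~\cite{CPST}). We use it only for Theorem~\ref{main:hom}.

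\begin{lemma}\label{lem:domain}
In case {\normalfont(H)}, let $\Lambda\subseteq\Lambda'$ be domains. Then $(|\varphi_x|)_{x\in\Lambda}$ is stochastically smaller under $\mu_\Lambda$ than under $\mu_{\Lambda'}$.
\end{lemma}

\begin{proof}
The possible values $g$ of $|\varphi|$ under $\mu_{\Lambda'}$ are closed under $\vee$ and $\wedge$. The probability of $g$ is proportional to $2^{k(g)}$, where $k(g)$ is the number of components of the subgraph induced by $\{g>0\}$.

Let $E(g)$ be the set of pairs of odd vertices that have a common neighbour in $\{g>0\}$. All odd vertices of $\Lambda'$ lie in $\{g>0\}$, so $k(g)$ is the number of components of the graph on these vertices with edge set $E(g)$. We have $E(g\vee g')=E(g)\cup E(g')$ and $E(g\wedge g')\subseteq E(g)\cap E(g')$. The number of components is a decreasing supermodular function of the edge set, and therefore the law of $|\varphi|$ satisfies the lattice condition.

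Conditioning on the decreasing event that $|\varphi|$ vanishes on $N(\Lambda)$ turns the law of $\varphi$ on $\Lambda$ into $\mu_\Lambda$. The claim follows from Theorem~\ref{thm:AD}(ii).
\end{proof}

\section{Sketch of proof}\label{sec:sketch}

Suppose that the height is unlikely to be $0$ at every vertex that has distance at least $L$ from the boundary. We choose exponentially many well-separated vertices on the sphere of radius $r$ around $o$, call them \emph{pins}, and make them part of the boundary. We then raise the pins from $0$ to $1$, one after the other, and estimate the effect on the probability of $\varphi_o\geq1$ in two ways.

On the one hand, the effects of all the pins add up to at most $1$. So some pin $y$ has an effect of at most about $\gr^{-r}$.

On the other hand, we follow the effect of $y$ along a shortest path to $o$. It reaches the vertex at distance $L$ from $y$ with a strength that does not depend on $r$ (Lemma~\ref{lem:start}). From there on, the heights are rarely close to $0$, even though some pins have already been raised; this is what \eqref{eq:sandwich} guarantees. Consecutive variables $s_x$ along the path therefore rarely differ (Lemma~\ref{lem:cross}). Positive association lets us multiply the effects of the single steps (Lemma~\ref{lem:chain}), so each step loses only a factor close to $1$. For large $r$ the two estimates contradict each other.

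\section{The proof}\label{sec:proof}

We prove four lemmas in Section~\ref{sec:prep} and combine them in Section~\ref{sec:main}.

\subsection{Preparatory lemmas}\label{sec:prep}

We begin with the product inequality for correlations, a standard consequence of conditional association. A \emph{threshold variable} is a function of the form $\mathbf 1\{\varphi_v\geq k\}$.

\begin{lemma}\label{lem:chain}
Let $\nu$ be a probability measure on configurations that satisfies the lattice condition. Let $X,Y,Z$ be threshold variables with $0<\nu(Y=1)<1$. Then
\[
\Cov_\nu(X,Z)\ \geq\ \Cov_\nu(X,Y)\cdot\big(\nu(Z=1\mid Y=1)-\nu(Z=1\mid Y=0)\big).
\]
\end{lemma}

\begin{proof}
The events $\{Y=0\}$ and $\{Y=1\}$ are closed under $\vee$ and $\wedge$. By Theorem~\ref{thm:AD}(ii), the covariance of $X$ and $Z$ conditional on $Y$ is non-negative. Hence $\Cov_\nu(X,Z)\geq\Cov_\nu(X,\mathbb E_\nu[Z\mid Y])$. Now $\mathbb E_\nu[Z\mid Y]$ is an affine function of $Y$, and its slope is the bracket in the statement.
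\end{proof}

The next lemma bounds the jumps along an edge. It allows us to include potentials without a hard constraint.

\begin{lemma}\label{lem:jump}
In case {\normalfont(P)}, let $\Lambda$ be a domain, let $\tau$ take values in $\{0,1\}$, and let $xv$ be an edge with $x\in\Lambda$. For all integers $b$ and $j\geq0$, and with $m:=\max\{b,1\}$,
\[
\mu^\tau_\Lambda(\varphi_x=m+j,\ \varphi_v=b)\ \leq\ e^{-U(j)}\,\mu^\tau_\Lambda(\varphi_x=m,\ \varphi_v=b).
\]
The same holds with $1-\varphi$ in place of $\varphi$.
\end{lemma}

\begin{proof}
Let $W'$ be the weight without the factor of the edge $xv$. It satisfies the lattice condition, too. Let $A_k$ be the set of configurations that extend $\tau$ and have $\varphi_v=b$ and $\varphi_x=m+k$. Let $C_k$ be the set of those that equal $m$ on $N(\Lambda)\cup\{v\}$ and have $\varphi_x=m+k$. All these sets have finite $W'$-weight, and $W'(C_0)>0$.

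Since $m\geq b$ and $m\geq\tau$, we have $A_j\vee C_0\subseteq C_j$ and $A_j\wedge C_0\subseteq A_0$. So Theorem~\ref{thm:AD}(i) gives
\[
W'(A_j)W'(C_0)\leq W'(C_j)W'(A_0).
\]
The first paragraph of the proof of Lemma~\ref{lem:logconcave}, with $W'$ for $W$ and $N(\Lambda)\cup\{v\}$ for $N(\Lambda)$, shows that $W'(C_j)\leq W'(C_0)$. Hence $W'(A_j)\leq W'(A_0)$. To restore the edge $xv$, note that $U(m-b+j)\geq U(m-b)+U(j)$, because $U$ is convex and $U(0)=0$.

The last assertion holds because $1-\varphi$ has law $\mu_\Lambda^{1-\tau}$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $\Lambda$ be a domain, let $\tau$ take values in $\{0,1\}$, and let $x,x'\in\Lambda\cap V_0$ have distance $\ell$. Set $q:=\mu_\Lambda(\varphi_x=0)$. Then
\[
\mu^\tau_\Lambda(s_x=0)\geq\frac{1-q}2,\qquad \mu^\tau_\Lambda(s_x=1)\geq\frac{1-q}2,\qquad \mu^\tau_\Lambda(s_x\neq s_{x'})\leq3\zeta q.
\]
\end{lemma}

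\begin{proof}
The first two bounds follow from \eqref{eq:sandwich} and the symmetry of $\mu_\Lambda$. For the third, we first observe that
\[
\mu^\tau_\Lambda(s_x\neq s_{x'})\leq\zeta\,\mu^\tau_\Lambda(\varphi_x\in\{0,1\}).
\]
In case (H) this holds because $|\varphi_x-\varphi_{x'}|\leq1$. In case (P) it follows by summing Lemma~\ref{lem:jump}, with $v=x'$, over all $b\leq0$ and $j\geq0$, once for $\varphi$ and once for $1-\varphi$. By \eqref{eq:sandwich} and Lemma~\ref{lem:logconcave},
\[
\mu^\tau_\Lambda(\varphi_x\in\{0,1\})\leq\mu_\Lambda(\varphi_x\geq-1)-\mu_\Lambda(\varphi_x\geq2)=\mu_\Lambda(|\varphi_x|\leq1)\leq3q.\qedhere
\]
\end{proof}

Lemma~\ref{lem:cross} gives nothing close to a pin, where $q$ is not small. The last lemma bridges this stretch.

Suppose that $\tau^0,\tau^1:N(\Lambda)\to\{0,1\}$ differ only at a vertex $y$, where $\tau^i_y=i$. We call $\nu:=\frac12(\mu_\Lambda^{\tau^0}+\mu_\Lambda^{\tau^1})$ a \emph{mixture at $y$}. The configurations extending $\tau^0$ or $\tau^1$ are closed under $\vee$ and $\wedge$, and on them $\nu(\varphi)$ is the product of $W(\varphi)$ and a function of $\varphi_y$. So $\nu$ satisfies the lattice condition. Moreover, every threshold variable $X$ satisfies
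\begin{equation}\label{eq:cov}
4\Cov_\nu(s_y,X)=\mu_\Lambda^{\tau^1}(X=1)-\mu_\Lambda^{\tau^0}(X=1).
\end{equation}

\begin{lemma}\label{lem:start}
For every even $L\geq2$ there is an $\eta>0$, depending only on $L$, $\Delta$ and $U$, with the following property. Let $\Lambda$ be a domain, and let $\nu$ be a mixture at $y\in N(\Lambda)$. Let $z$ be a vertex at distance $L$ from $y$ such that $B(z,L+2)\setminus\{y\}\subseteq\Lambda$ and $\mu_\Lambda(\varphi_z=0)\leq\frac12$. Then $\Cov_\nu(s_y,s_z)\geq\eta$.
\end{lemma}

\begin{proof}
Write $\nu^i:=\mu_\Lambda^{\tau^i}$ and $B:=B(z,L+2)$. The size of $B$ is bounded in terms of $L$ and $\Delta$. As $L$ is even, $z$ and all vertices at distance $L+2$ from $z$ lie in $V_0$.

\medskip\noindent\textbf{Case 1:} \emph{There is a largest $M$ with $U(M)<\infty$.}

This includes (H), with $M=\frac12$. Let $Y:=\mathbf 1\{\varphi_z\geq ML+1\}$. Since $\varphi_y=0$ under $\nu^0$, we have $\nu^0(Y=1)=0$. We now bound $\nu^1(Y=1)$ from below.

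Let $F$ be the set of configurations in the support of $\nu^1$ that are non-negative on $B\cap V_0$. By \eqref{eq:sandwich} and symmetry, each single height in $B\cap V_0$ is non-negative with probability at least $\frac12$. So $\nu^1(F)\geq2^{-|B|}$ by Theorem~\ref{thm:AD}(ii).

For $v\in B$ set $\psi_v:=1+M(L-d(v,z))$. Given $\varphi\in F$, let $\varphi'$ equal $\varphi\vee\psi$ on $B$ and $\varphi$ elsewhere. We have $\psi_y=1=\varphi_y$, and $\psi_v=1-2M\leq0\leq\varphi_v$ whenever $d(v,z)=L+2$. Hence $\varphi'$ is a configuration that extends $\tau^1$ and changes by at most $M$ along every edge. It satisfies $Y=1$ and $W(\varphi')\geq e^{-U(M)\Delta|B|}W(\varphi)$. Since $B$ is connected and contains $y$, each $\varphi'$ arises from at most $(2M+1)^{|B|}$ configurations $\varphi$. Therefore
\[
\nu^1(Y=1)\geq\eta_0:=\big(2(2M+1)e^{U(M)\Delta}\big)^{-|B|}.
\]
As $Y=1$ implies $s_z=1$, Lemma~\ref{lem:chain} and \eqref{eq:cov} yield
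\[
\Cov_\nu(s_y,s_z)\geq\Cov_\nu(s_y,Y)\cdot\nu(s_z=0\mid Y=0)\geq\frac{\eta_0}{4}\,\nu(s_z=0)\geq\frac{\eta_0}{16},
\]
where the last step uses \eqref{eq:sandwich} and $\mu_\Lambda(\varphi_z=0)\leq\frac12$.

\medskip\noindent\textbf{Case 2:} \emph{$U$ is finite on all of $\Z$.}

Let $y=u_0,u_1,\dots,u_L=z$ be a shortest path, and set $Q:=\{u_1,\dots,u_L\}$. Then $y\in N(Q)\subseteq B$. For $\psi:N(Q)\to\Z$, let $f(\psi)$ be the probability of $s_z=1$ given that the heights outside $Q$ agree with $\psi$ on $N(Q)$. The function $f$ is increasing, and it does not depend on $\Lambda$ or the boundary values. Let $\psi^+$ arise from $\psi$ by adding $1$ at $y$.

We claim that $f(\psi^+)>f(\psi)$. Our path is induced. So, given $\psi$, the heights along it form a Markov chain started at $\psi_y$. Its $k$th step goes from $a$ to $c$ with probability proportional to $e^{-U(c-a)}g_k(c)$, where $g_k>0$ does not depend on $\psi_y$. Replacing $a$ by $a+1$ multiplies these weights by $e^{U(c-a)-U(c-a-1)}$, which is non-decreasing and non-constant in $c$. This strictly increases the expectation of every bounded, non-decreasing, non-constant function of $c$. By backward induction on $k<L$, the probability of $s_z=1$ given $\varphi_{u_k}=a$ is strictly increasing in $a$. The case $k=0$ is the claim.

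Next, let $xv$ be an edge with $x\in\Lambda$, and let $T$ be a positive integer. By Lemma~\ref{lem:jump}, each of the events $\varphi_x\geq\max\{\varphi_v,1\}+T$ and $\varphi_x\leq\min\{\varphi_v,0\}-T$ has $\nu^0$-probability at most $\sum_{j\geq T}e^{-U(j)}$. A union bound along a spanning tree of $B$ rooted at $y$ gives a number $K=K(L,\Delta,U)$ such that $|\varphi|\leq K$ on $B$ with $\nu^0$-probability at least $\frac12$.

There are only finitely many possibilities for the graph induced by $B$, the path in it, and a function $\psi$ with $|\psi|\leq K$. Let $\eta_1>0$ be the least value of $f(\psi^+)-f(\psi)$ among them. Couple $\varphi^0\sim\nu^0$ and $\varphi^1\sim\nu^1$ so that $\varphi^0\leq\varphi^1$, and let $\psi^0,\psi^1$ be their restrictions to $N(Q)$. Then $\psi^1\geq(\psi^0)^+$, and by \eqref{eq:cov},
\[
4\Cov_\nu(s_y,s_z)=\mathbb E\big[f(\psi^1)-f(\psi^0)\big]\geq\eta_1/2.\qedhere
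\]
\end{proof}

\subsection{Proof of Theorems~\ref{main:potential} and~\ref{main:hom}}\label{sec:main}

Both theorems follow from the next statement, in which $G$ need not be transitive.

\begin{proposition}\label{prop:main}
Fix a model on a connected graph $G$ of bounded degree with $\gr>1$, and set $p:=(1-\gr^{-\ell})/(7\zeta)$. For every even $L\geq2$ there are a domain $\Lambda$ and a vertex $x\in V_0$ such that $B(x,L-1)\subseteq\Lambda$ and $\mu_\Lambda(\varphi_x=0)>p$.
\end{proposition}

\begin{proof}
Suppose that this fails for some $L$. Set $\theta:=1-6\zeta p/(1-p)$. Since $0<p<\frac17$,
\begin{equation}\label{eq:theta}
1>\theta>1-7\zeta p=\gr^{-\ell}.
\end{equation}

Fix $o\in V_0$ and an even $r>L$, and let $S_r$ be the set of vertices at distance exactly $r$ from $o$. Let $P=\{y_1,\dots,y_n\}$ be a maximal subset of $S_r$ whose vertices have pairwise distance greater than $2L+2$. By maximality, $|S_r|\leq Cn$, where $C$ depends only on $L$ and $\Delta$. Set
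\[
\Lambda:=B(o,r+3)\setminus P .
\]
Then $N(\Lambda)=P\cup S_{r+4}\subseteq V_0$, so $\Lambda$ is a domain.

For $0\leq i\leq n$, let $\tau_i$ equal $1$ on $\{y_1,\dots,y_i\}$ and $0$ on the rest of $N(\Lambda)$. The $n$ differences $\mu_\Lambda^{\tau_i}(s_o=1)-\mu_\Lambda^{\tau_{i-1}}(s_o=1)$ add up to at most $1$. Choose an $i$ for which the difference is at most $1/n$. Let $y:=y_i$, and let $\nu$ be the mixture at $y$ given by $\tau_{i-1}$ and $\tau_i$. By \eqref{eq:cov},
\begin{equation}\label{eq:upper}
\Cov_\nu(s_y,s_o)\leq\frac1{4n}.
\end{equation}

Let $o=v_0,v_1,\dots,v_r=y$ be a shortest path. If $j\leq r-L$ is a multiple of $\ell$, then $v_j\in V_0$ and $B(v_j,L-1)\subseteq B(o,r-1)\subseteq\Lambda$. By our assumption,
\begin{equation}\label{eq:wide}
\mu_\Lambda(\varphi_{v_j}=0)\leq p\qquad\text{for all such }j.
\end{equation}
Let $z:=v_{r-L}$. The ball $B(z,L+2)$ lies in $B(o,r+2)\cap B(y,2L+2)$, so $y$ is its only vertex outside $\Lambda$. Thus Lemma~\ref{lem:start} gives $\Cov_\nu(s_y,s_z)\geq\eta$, where $\eta>0$ does not depend on $r$.

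Now let $j$ be a multiple of $\ell$ with $\ell\leq j\leq r-L$, and write $x:=v_j$ and $x':=v_{j-\ell}$. The bounds of Lemma~\ref{lem:cross} hold for both measures in the mixture, and hence for $\nu$. Together with \eqref{eq:wide}, they give
\[
\nu(s_{x'}=1\mid s_x=1)-\nu(s_{x'}=1\mid s_x=0)\ \geq\ 1-\frac{\nu(s_x\neq s_{x'})}{\min\{\nu(s_x=0),\nu(s_x=1)\}}\ \geq\ \theta .
\]
By Lemma~\ref{lem:chain}, $\Cov_\nu(s_y,s_{x'})\geq\theta\Cov_\nu(s_y,s_x)$. Applying this along the path from $z$ to $o$, we obtain
\[
\Cov_\nu(s_y,s_o)\geq\eta\,\theta^{(r-L)/\ell}\geq\eta\,\theta^{r/\ell}.
\]

Comparison with \eqref{eq:upper} shows that $|S_r|\leq Cn\leq\frac{C}{4\eta}\theta^{-r/\ell}$ for every even $r>L$. Since $|S_{r+1}|\leq\Delta|S_r|$, it follows that $\gr\leq\theta^{-1/\ell}$. This contradicts \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:potential}]
Apply Proposition~\ref{prop:main} in case (P) for $L=2,4,\dots$, and move $x$ to $o$ by an automorphism. After passing to a subsequence, this gives increasing domains $\Lambda_n$ that exhaust $V$ and satisfy $\mu_{\Lambda_n}(\varphi_o=0)\geq p$. The tail bound follows from Lemma~\ref{lem:logconcave}.

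By Lemma~\ref{lem:jump} and induction on the distance from $o$, the height at every other vertex is tight as well. So a further subsequence converges to a probability measure on $\Z^V$. It is a Gibbs measure, because the conditional law in a finite set depends on only finitely many heights outside that set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:hom}]
Choose an even $L$ with $\Lambda\subseteq B(o,L-1)$. Apply Proposition~\ref{prop:main} in case (H), and move $x$ to $o$ by an automorphism. As $x$ and $o$ are both even, this automorphism preserves the two classes. We obtain a domain $\Lambda'\supseteq\Lambda$ with $\mu_{\Lambda'}(\varphi_o=0)>p$. By Lemma~\ref{lem:domain}, $\mu_\Lambda(\varphi_o=0)>p$. Since $h=2\varphi$, the tail bound follows from Lemma~\ref{lem:logconcave}.

Now let $\Lambda_1\subseteq\Lambda_2\subseteq\cdots$ be domains exhausting $V$. By Lemma~\ref{lem:domain}, we can couple the absolute values $g_n$ of the uniform homomorphisms on these domains so that $g_n\leq g_{n+1}$ on $\Lambda_n$. By the tail bound, $g_n$ almost surely stabilises at every vertex. Call the limit $g$.

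Given $g_n$, the homomorphism on $\Lambda_n$ arises by choosing independent uniform signs for the components of $\{g_n>0\}$. Two vertices lie in the same component of $\{g>0\}$ if and only if they lie in the same component of $\{g_n>0\}$ for all large $n$. Hence the homomorphisms converge in law. Any two exhaustions can be interlaced, so the limit does not depend on the exhaustion. It is therefore invariant under the automorphisms that preserve the two classes.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We used transitivity only to move the vertex $x$ of Proposition~\ref{prop:main} to $o$. In a quasi-transitive graph, $x$ can be moved to within bounded distance of $o$, in case (H) by an automorphism that preserves the two classes. So all our models are also localised on quasi-transitive graphs of exponential growth, with constants that now depend on the graph.

For a general potential, Theorem~\ref{main:potential} gives tightness only along a suitable exhaustion. The reason is that we have no analogue of Lemma~\ref{lem:domain}, even for uniform $M$-Lipschitz functions with $M\geq2$.

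\begin{problem}
Let $G$ be a transitive graph of exponential growth, and let $U$ be a potential. Is the variance of $\varphi_o$ under $\mu_\Lambda$ bounded uniformly over all finite sets $\Lambda$?
\end{problem}

Finally, we do not prove Conjecture~\ref{conj} for graphs of subexponential growth, such as $\Z^3$ or the Cayley graphs of groups of intermediate growth. Our argument loses a constant factor at every step along the path, and only an exponential number of pins can make up for this.

\end{document}
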